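\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cQ}{{\mathcal Q}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Amp}{Amp}
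\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Finiteness of models and the cone conjecture]
{Finiteness of models implies the pseudo-effective cone conjecture for Calabi-Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Calabi-Yau manifold of any dimension satisfies the pseudo-effective version of the Kawamata-Morrison cone conjecture if it has finitely many terminal models up to isomorphism. In odd dimension we reduce both this conjecture and the boundedness of Calabi-Yau manifolds up to flops to a degree bound for varieties of Picard number one. Morrison's ample cone conjecture follows unconditionally for Calabi-Yau manifolds without small contractions.
\end{abstract}

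\maketitle
\tableofcontents

\section{Introduction}

A {\em Calabi-Yau manifold} is a simply connected complex projective manifold $X$ of dimension $n\geq 3$, with trivial canonical bundle, such that $H^0(X,\Omega^p_X)=0$ for $0<p<n$. A {\em model} of $X$ is a normal projective variety $Y$ with canonical singularities and $K_Y\sim 0$, together with a birational map $X\dashrightarrow Y$. The model is {\em terminal} if $Y$ has terminal singularities, or equivalently if the map is an isomorphism in codimension one. It is {\em minimal} if it is terminal and $\Q$-factorial. We speak of {\em marked} models when two models are identified only by isomorphisms compatible with the maps from $X$.

Put $\Lambda:=\Pic(X)$. Let $\Nef_X$, $\Mov_X$ and $\Eff_X$ be the nef, the closed movable and the effective cone in $\Lambda_\R$. For a convex cone $\cC$, write $\cC^+$ for the convex hull of the rational points in its closure.

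\begin{defi}
Let a group $G$ act linearly on $\Lambda$ and preserve a cone $\cC\subset\Lambda_\R$. The {\em cone conjecture holds for $(\cC,G)$} if the image of $G$ in $GL(\Lambda)$ has a fundamental domain in $\cC$ which is a cone generated by finitely many integral classes.
\end{defi}

Morrison and Kawamata predicted this for the nef cone with the group $\Aut(X)$, and for the movable cone with the group $\Bir(X)$ \cite{Mo,Ka2}. The analogous statements are known for surfaces \cite{To} and for irreducible holomorphic symplectic manifolds \cite{MY,AV}. They are also known for rationally connected Calabi-Yau pairs, given good minimal models \cite{Xu}. A principal reason for interest in the prediction is that it implies the following form of a conjecture of Kawamata and Matsuki (see \cite[Appendix A]{Se}).

\begin{conj}\label{conj-finite}
The terminal models of $X$ fall into finitely many isomorphism classes of varieties.
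\end{conj}

In the symplectic case, Markman and Yoshioka deduce the ample cone conjecture and the finiteness of models from one boundedness statement, which concerns the Beauville-Bogomolov-Fujiki form \cite{MY}. Calabi-Yau manifolds have no such form and no global Torelli theorem. Our main result is that the finiteness of models, by itself, produces the birational automorphisms which the cone conjecture asks for.

\begin{thm}[Theorem \ref{thm-main} below]\label{thm-intro}
If Conjecture \ref{conj-finite} holds for $X$, then the cone conjecture holds for $(\Eff_X^+,\Bir(X))$.
\end{thm}

By \cite{Se}, Conjecture \ref{conj-finite} holds as soon as the terminal models of $X$ lie in a bounded family. Thus Yau's boundedness conjecture, stated for Calabi-Yau varieties with terminal singularities, implies this version of the cone conjecture in every dimension.

\begin{rem}
Kawamata's formulation uses the cones $\Nef_X\cap\Eff_X$ and $\Mov_X\cap\Eff_X$, and it includes a nonvanishing statement. Suppose that good minimal models exist in dimension $n$, as announced in \cite{OAI,HJL}. Then Kawamata's movable cone conjecture for $X$ is {\em equivalent} to Conjecture \ref{conj-finite} together with the equality $\Eff_X=\Eff_X^+$ (Corollary \ref{cor-equiv}). No other statement of this paper depends on the abundance conjecture.
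\end{rem}

In odd dimension only the models of Picard number one matter, and the result is uniform in $X$. The {\em degree} of such a model is $H^n$, where $H$ is the ample generator of its Picard group.

\begin{thm}[Theorem \ref{thm-odd} below]\label{thm-intro-odd}
Fix an odd integer $n\geq3$ and a number $v\geq1$. Consider the Calabi-Yau $n$-folds $X$ having no terminal model of Picard number one and degree greater than $v$. They form a bounded family up to flops, and each of them satisfies the cone conjecture for $(\Eff_X^+,\Bir(X))$.
\end{thm}

The following consequence involves no conjectural hypothesis.

\begin{cor}[Corollary \ref{cor-nef} below]
Every Calabi-Yau manifold without small contractions satisfies the cone conjecture for $(\Nef_X^+,\Aut(X))$. In each odd dimension, those of Picard number at least two form finitely many deformation families.
\end{cor}

We do not prove Conjecture \ref{conj-finite}, and so we do not settle the cone conjecture in general.

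The closest earlier work in arbitrary dimension is that of Serebrennikov \cite{Se}, which we use. He derives from bounded polarizations two {\em consequences} of the cone conjecture. In dimension three a proof of the cone conjecture has been proposed by Li \cite{Li}, and boundedness is studied in \cite{B1,B2}. Contractions of threefolds to Picard number one are singled out in \cite[Section 6]{JS}. For $n=3$ our results may overlap with these works, and we claim no priority in that dimension.

The proofs rest on a two-sided estimate for $c_2(X)$, Proposition \ref{prop-c2}. Section \ref{sec-foliation} builds on the Seshadri-exceptional foliations of Hwang-Keum and Nakamaye \cite{HK,Na}. The reduction modulo $p$ in Section \ref{sec-gap} is modelled on the nonvanishing argument of \cite{OAI} (see also \cite{HJL}), which compares jets on a projective bundle over $X\times X$ with Frobenius direct images along the diagonal. We apply that idea to the tangent bundle in place of a line bundle.

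\section{Proof of the main theorems}\label{sec-main}

Minimal models of $X$ are isomorphic to $X$ in codimension one, so we identify their divisor class groups with $\Lambda$. We use the following consequences of \cite{BCHM} and of the cone and base point free theorems.

Every model $Y$ is dominated by a minimal model, and pull-back embeds $N^1(Y)_\R$ in $\Lambda_\R$. Every big $\Q$-divisor on $X$ has the form
\begin{equation}\label{eq-zariski}
D=\phi^*H+E,
\end{equation}
where $\phi:X\dashrightarrow Y$ is a model, $H=\phi_*D$ is ample, $H^n=\vol(D)$, and $E$ is effective and $\phi$-exceptional. The nef cone of a model is locally rational polyhedral inside the big cone. A big class on its boundary is ample on a model of smaller Picard number.

Write $\xi\leq\xi'$ if $\xi'-\xi$ is pseudo-effective. For $\beta$ nef and $\alpha$ nef and big, Siu's inequality \cite[Theorem 2.2.15]{La} gives
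\begin{equation}\label{eq-siu}
(\alpha^n)\,\beta\ \leq\ n\,(\beta\cdot\alpha^{n-1})\,\alpha .
\end{equation}
By resolving the base locus, the same holds if a multiple of $\beta$ moves without fixed components.

\begin{defi}
A big class $\alpha$ defines the norm $\|\xi\|_\alpha:=\min\{t : -t\alpha\leq\xi\leq t\alpha\}$ on $\Lambda_\R$. The {\em depth} of $\alpha$ is
\[
\lambda(\alpha)\ :=\ \vol(\alpha)^{1/n}\cdot\min_{0\neq\xi\in\Lambda}\|\xi\|_\alpha .
\]
Let $\lambda_{\max}(X)$ be its supremum over the big cone, and let $\lambda_Y$ be its supremum over the ample cone $\Amp_Y$ of a model $Y$.
\end{defi}

The depth is invariant under scaling and under $\Bir(X)$. Hence $\lambda_Y$ depends only on the isomorphism class of $Y$. Moreover
\begin{equation}\label{eq-lipschitz}
K^{-1}\alpha\leq\alpha'\leq K\alpha\quad\Longrightarrow\quad\lambda(\alpha')\geq K^{-2}\lambda(\alpha),
\end{equation}
so $\lambda$ is continuous. In (\ref{eq-zariski}) we have $\lambda(\phi^*H)\geq\lambda(D)$. Thus $\lambda_{\max}(X)=\sup_Y\lambda_Y$.

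A minimal model $X'$ is smooth in codimension two. So $c_2(X')\cdot\alpha^{n-2}$ is defined by restriction to complete intersection surfaces, and it is a polynomial in $\alpha$. The next statement will be established in Sections \ref{sec-slopes} and \ref{sec-gap}.

\begin{prop}\label{prop-c2}
There are positive constants $T,c,C$, depending only on $n$, with the following property. Let $X'$ be a minimal model dominating a model $Y$, and let $\alpha\in\Amp_Y$ satisfy $\lambda(\alpha)>T$. Then $Y$ is terminal, and
\begin{equation}\label{eq-c2}
c\,(\alpha^n)^{\frac{n-2}{n}}\ \leq\ c_2(X')\cdot\alpha^{n-2}\ \leq\ C\,(\alpha^n)^{\frac{n-2}{n}} .
\end{equation}
\end{prop}

We need three results from the literature.
\begin{enumerate}
\item[(L)] Let $\cC\subset\Lambda_\R$ be an open convex cone containing no line and preserved by $G\subset GL(\Lambda)$. Then $G$ has finitely many orbits on the extreme points of the convex hull of $\cC\cap\Lambda$, if and only if $G\cdot\Pi\supset\cC$ for some rational polyhedral cone $\Pi\subset\cC^+$. In that case $G\cdot\Pi=\cC^+$, and the cone conjecture holds for $(\cC^+,G)$ \cite[Section 4]{Lo}.
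\item[(B)] Projective klt $n$-folds with $K\equiv0$, which carry a nef and big integral $\Q$-Cartier divisor of bounded volume, form a bounded family \cite[Corollary 1.6]{Bi}.
\item[(S)] Models of $X$ which lie in a bounded family fall into finitely many isomorphism classes. On each model $Y$, the group $\Aut(Y)$ has finitely many orbits of ample Cartier classes of given volume. These are Theorems A and B of \cite{Se}, in the form proved there for klt pairs.
\end{enumerate}

\begin{lem}\label{lem-criterion}
Suppose that $\lambda_{\max}(X)<\infty$. Then the cone conjecture holds for $(\Eff_X^+,\Bir(X))$, and $X$ has a big line bundle of volume at most $\lambda_{\max}(X)^n$.
\end{lem}

\begin{proof}
Let $D$ be an extreme point of the convex hull of the big integral classes. Such points exist: minimize a general linear form which is positive on the pseudo-effective cone. For $0\neq\xi\in\Lambda$ the classes $D\pm\xi$ are not both big, so $\|\xi\|_D\geq1$. Hence $\vol(D)\leq\lambda_{\max}(X)^n$.

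Write $D$ as in (\ref{eq-zariski}). The coefficients of $E$ are less than $1$, since otherwise $D\pm E_j$ would be big for a component $E_j$. By (B) and (S) there are finitely many possible $Y$ up to isomorphism. Their class groups are finitely generated, so $rH$ is Cartier for a fixed $r$. By (S) again, there are finitely many pairs $(\phi,H)$ modulo $\Bir(X)$. For each of them there are finitely many $E$, as $rE$ is integral. Now apply (L).
\end{proof}

\begin{thm}\label{thm-main}
If Conjecture \ref{conj-finite} holds for $X$, then $\lambda_{\max}(X)<\infty$. Consequently, the cone conjecture holds for $(\Eff_X^+,\Bir(X))$.
\end{thm}

\begin{proof}
Models which are not terminal have $\lambda_Y\leq T$. So if $\lambda_{\max}(X)=\infty$, then $\lambda_Y=\infty$ for some $Y$. Choose such a $Y$ with least Picard number $\rho$. The depth is uniformly bounded on the ample cones of all models of smaller Picard number. Take $\alpha_i\in\Amp_Y$ with $\alpha_i^n=1$ and $\lambda(\alpha_i)\to\infty$. For each fixed $K$ and all large $i$, the convex set
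\begin{equation}\label{eq-ball}
\{\alpha\in N^1(Y)_\R\ :\ K^{-1}\alpha_i\leq\alpha\leq K\alpha_i\}
\end{equation}
misses the boundary of $\Amp_Y$, by (\ref{eq-lipschitz}). It therefore consists of ample classes, and they satisfy (\ref{eq-c2}).

By John's theorem there are linear isomorphisms $g_i:\R^\rho\to N^1(Y)_\R$ with $|x|\leq\|g_ix\|_{\alpha_i}\leq\sqrt\rho\,|x|$. Fix a minimal model $X'$ over $Y$ and set
\[
f_i(x):=(g_ix)^n,\qquad q_i(x):=c_2(X')\cdot(g_ix)^{n-2},\qquad e_i:=g_i^{-1}\alpha_i .
\]
The polynomials $f_i$ and $q_i$ are uniformly bounded on the ball of radius $1/(2\sqrt\rho)$ about $e_i$. Pass to a subsequence along which $e_i\to e$, $f_i\to f$, $q_i\to q$, and the inverse images of the big cone converge to an open convex cone $\cC$. This cone contains $e$. It contains no line, by the choice of $g_i$.

If $x\in\cC$, then $g_ix$ lies in (\ref{eq-ball}) for a fixed $K$ and large $i$. Hence
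\begin{equation}\label{eq-limit}
f>0\quad\mbox{and}\quad c\,f^{\frac{n-2}{n}}\leq q\leq C\,f^{\frac{n-2}{n}}\qquad\mbox{on }\cC.
\end{equation}
Write the polarization of $f$ as a product. Passing to the limit in (\ref{eq-siu}), we see that
\[
n(e\cdot x^{n-1})\,x-f(x)\,e\qquad\mbox{and}\qquad n(x\cdot e^{n-1})\,e-x
\]
lie in $\overline\cC$ for all $x\in\overline\cC$. The first expression shows that $f$ vanishes on the boundary of $\cC$. The second shows that $x\cdot e^{n-1}>0$ on $\overline\cC\setminus\{0\}$.

Suppose that $\rho\geq2$, and let $\xi\neq0$ satisfy $\xi\cdot e^{n-1}=0$. The line $e+u\xi$ meets $\cC$ in a bounded interval. At an end point, $f(e+u\xi)$ vanishes to some order $a\geq1$. By (\ref{eq-limit}), the polynomial $q(e+u\xi)$ vanishes there to order $a-2a/n$. So $a$ is $n/2$ or $n$. There are two end points and $\deg f=n$, so $a=n/2$ at both. Thus $n$ is even. As the linear term in $u$ is zero,
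\[
f(e+u\xi)=(1-b(\xi)u^2)^{n/2},\qquad b(\xi)>0 .
\]
The coefficient of $u^2$ shows that $b$ is a quadratic form. Hence $f$ is a power of a non-degenerate quadratic form. Such a power is semistable for $SL_\rho$, by the Hilbert-Mumford criterion.

There is therefore a homogeneous $SL_\rho$-invariant $I$ of positive degree with $I(f)\neq0$. This is trivially true for $\rho=1$ as well. Computing determinants in a basis of $N^1(Y)$, we have $I(f_i)=\mbox{const}\cdot\det(g_i)^k$ for some $k>0$. So $|\det g_i|$ has a positive limit. By Minkowski's theorem, $N^1(Y)\subset\Lambda$ contains non-zero classes $\xi_i$ with $\|\xi_i\|_{\alpha_i}$ bounded. This contradicts $\lambda(\alpha_i)\to\infty$.
\end{proof}

\begin{thm}\label{thm-odd}
Let $n$ be odd and $v\geq1$. Suppose that every terminal model of $X$ of Picard number one has degree at most $v$. Then $\lambda_{\max}(X)\leq C'v^{1/n}$, where $C'$ depends only on $n$. The cone conjecture holds for $(\Eff_X^+,\Bir(X))$, and some minimal model of $X$ lies in a bounded family depending only on $n$ and $v$.
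\end{thm}

\begin{proof}
Implied constants depend only on $n$. Let $K>1$ be a large constant. Let $\alpha$ be nef on a minimal model $X'$, with $\alpha^n=1$ and with depth large compared to $K$. We claim that $\beta\cdot\alpha^{n-1}<K$ for every nef class $\beta$ on $X'$ with $\beta^n=1$.

If not, by connectedness there is such a $\beta$ with $\beta\cdot\alpha^{n-1}=K$. Applying (\ref{eq-siu}) twice gives
\begin{equation}\label{eq-comparable}
\beta\leq nK\alpha,\qquad\alpha\leq n(nK)^{n-1}\beta .
\end{equation}
So every class $\alpha+s\beta$, $s\geq0$, has depth greater than $T$ and satisfies (\ref{eq-c2}).

The numbers $p_j:=\beta^j\cdot\alpha^{n-j}$ are log-concave. The ratios $s_j:=p_{j-1}/p_j$ thus increase from $s_1=1/K$ to $s_n\geq1$, and $s_{a+1}/s_a\geq K^{1/n}$ for some $0<a<n$. On $[s_a,s_{a+1}]$ we have $(\alpha+s\beta)^n\asymp p_as^a$. Substitute $s=u\sqrt{s_as_{a+1}}$ in $c_2(X')\cdot(\alpha+s\beta)^{n-2}$ and rescale. We get a polynomial $q(u)=\sum_{j\leq n-2}q_ju^j$ with
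\[
q(u)\asymp u^{b}\quad\mbox{on }[L^{-1},L],\qquad b:=a-2a/n,\quad L:=K^{1/(2n)} .
\]
All norms on polynomials of degree at most $n-2$ are equivalent. Hence $|q_j|=O(u_0^{b-j})$ whenever $[u_0,2u_0]\subset[L^{-1},L]$. As $n$ is odd, $|b-j|\geq1/n$ for every $j$. Taking $u_0=L^{-1}$ or $u_0=L/2$ gives $|q_j|=O(L^{-1/n})$. For large $K$ this contradicts $q(1)\asymp1$, and the claim follows.

By the claim, every non-zero nef class on $X'$ is big. So $\Nef_{X'}$ is rational polyhedral. An extremal ray is spanned by the ample generator $H$ of a model $Y$ of Picard number one. The class $\beta=H/(H^n)^{1/n}$ satisfies (\ref{eq-comparable}), so $\lambda(\alpha)=O(\lambda(H))$. In particular $Y$ is terminal. Since $\|H\|_H=1$, we have $\lambda(H)\leq(H^n)^{1/n}\leq v^{1/n}$. This bounds $\lambda_{\max}(X)$.

Lemma \ref{lem-criterion} gives the cone conjecture. Together with (B), it shows that some model of $X$ lies in a fixed bounded family. After stratification and \'etale base change, that family has a simultaneous $\Q$-factorial terminalization (see \cite[Proposition 2.9]{Xu}).
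\end{proof}

\begin{cor}\label{cor-equiv}
Assume that good minimal models exist in dimension $n$. The following are equivalent.
\begin{enumerate}
\item The cone conjecture holds for $(\Mov_X\cap\Eff_X,\Bir(X))$.
\item Conjecture \ref{conj-finite} holds for $X$, and $\Eff_X=\Eff_X^+$.
\end{enumerate}
They imply the cone conjecture for $(\Nef_{X'}\cap\Eff_X,\Aut(X'))$ on every minimal model $X'$.
\end{cor}

\begin{proof}
Under our assumption, \cite{GLSW} shows that (1) is equivalent to the cone conjecture for $(\Eff_X,\Bir(X))$. It also shows that (1) implies the last assertion, and the finiteness of minimal models up to isomorphism. Thus (2) implies (1), by Theorem \ref{thm-main}.

Assume (1). Then $\Eff_X=\Eff_X^+$, by (L). A model dominated by $X'$ is determined by a face of $\Nef_{X'}\cap\Eff_X$, and there are finitely many faces modulo $\Aut(X')$. This gives Conjecture \ref{conj-finite}.
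\end{proof}

\begin{cor}\label{cor-nef}
\begin{enumerate}
\item Suppose that $X$ has finitely many marked minimal models, for example that $X$ has no small contraction. Then the cone conjecture holds for $(\Nef_X^+,\Aut(X))$.
\item For odd $n$, the Calabi-Yau $n$-folds of Picard number at least two without small contractions form finitely many deformation families.
\end{enumerate}
\end{cor}

\begin{proof}
Minimal models are connected by flops. So if $X$ has no small contraction, then $X$ is its only marked terminal model. Part (2) now follows from Theorem \ref{thm-odd}.

We prove (1). Let $Y$ be a terminal model. For any class $\xi$ there is a small $\Q$-factorialization of $Y$ on which $-\xi$ is nef over $Y$. Hence $\Nef_Y$ is the intersection of the nef cones of the small $\Q$-factorializations of $Y$. There are thus finitely many terminal models, and Theorem \ref{thm-main} applies. The subgroup $\Aut(X)$ has finite index in $\Bir(X)$. So $\Aut(X)\cdot\Pi=\Eff_X^+$ for a cone $\Pi$ spanned by pseudo-effective integral classes $L_1,\dots,L_k$. By (L), it suffices to show that $\Pi\cap\Nef_X$ is rational polyhedral. We use Shokurov's polytope argument.

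By the cone theorem, $\Pi\cap\Nef_X$ is cut out of $\Pi$ by the extremal rays $R$ which are negative on some big class. Let $\Gamma_R$ be a curve of least degree in $R$. Fix an ample $H$. Effective $\Q$-divisors $D\equiv L_j+\epsilon H$, with $0<\epsilon\leq1$, have uniformly bounded multiplicities. So $(X,\tau D)$ is klt for a fixed $\tau>0$. The bound on lengths of extremal rays \cite{Ka1} gives $D\cdot\Gamma_R\geq-2n/\tau$, and hence $L_j\cdot\Gamma_R\geq-2n/\tau$. The integer vectors $(L_j\cdot\Gamma_R)_j$ are bounded below, so by Dickson's lemma only finitely many of them are minimal in the product order. The minimal ones suffice to cut out $\Pi\cap\Nef_X$.
\end{proof}

\section{A big divisor is balanced or defines a foliation}\label{sec-foliation}

In this section $V$ is a smooth projective variety of dimension $d$, and $A$ is a big $\Q$-divisor. The letters $c,C$ denote positive constants depending only on $d$. Integers $m$ are sufficiently divisible, and $R_m:=H^0(V,mA)$.

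Fix a countable algebraically closed field of definition $k_0$, which we enlarge when needed. A point is {\em generic} if it lies on no proper subvariety defined over $k_0$. Any two generic points are conjugate under $\Aut({\mathbb C}/k_0)$. The {\em width} of $A$ is
\[
w=w(A):=\sup\{\ord_x(s)/m\ :\ 0\neq s\in R_m\},\qquad x\mbox{ generic}.
\]
Counting jets gives $w^d\geq\vol(A)$.

A curve class is {\em movable} if it is non-negative on all effective divisors. Harder-Narasimhan filtrations exist with respect to a movable class, and $\mu_{\max}$ is additive under tensor products \cite{GKP}.

\begin{prop}\label{prop-dichotomy}
At least one of the following holds.
\begin{enumerate}
\item[(a)] $w\leq C\vol(A)^{1/d}$, and for large $m$ the space $R_m$ separates jets of order $\lfloor cwm\rfloor$ at generic points. We then call $A$ {\em balanced}.
\item[(b)] There is a foliation $\cF\subset T_V$ with algebraic leaves, of rank strictly between $0$ and $d$, with the following properties.
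\begin{enumerate}
\item[(i)] $\cF$ is invariant under the automorphisms of $V$ preserving the $\Q$-linear equivalence class of $A$.
\item[(ii)] Some non-zero $s\in R_m$ vanishes to order at least $wm/2$ along the leaf through a generic point.
\item[(iii)] Let $\gamma$ be a movable class for which $\Omega_V$ is semistable of degree $0$. Then $w\,(K_\cF\cdot\gamma)\leq C\,(A\cdot\gamma)$, where $K_\cF=-c_1(\cF)$.
\end{enumerate}
\end{enumerate}
\end{prop}

\begin{proof}
{\em Step 1: successive minima.}
Fix a generic point $x$. Let $B_t$ be the common zero locus of all $s\in R_m$, for all $m$, with $\ord_xs>tm$. Set $e_r:=\inf\{t:\dim_xB_t\geq r\}$. Then $0<e_1\leq\dots\leq e_d=w$, and
\begin{equation}\label{eq-AI}
e_1\cdots e_d\leq\vol(A),
\end{equation}
by \cite[Theorem 0.3]{AI}. Let $B$ be a component of $B_t$ through $x$. The differentiation lemma \cite[Section 2]{EKL} states that
\begin{equation}\label{eq-EKL}
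\ord_Bs\geq\ord_xs-tm\qquad\mbox{for all }s\in R_m .
\end{equation}

{\em Step 2: degrees in a direction.}
Let $y$ be generic and let $U\subset T_yV$ be a subspace. Let $\deg_Us$ be the degree of the leading form of $s$ at $y$ along a general translate of $U$. Put $\vartheta(U):=\sup\deg_U(s)/m$. The function $\vartheta$ is monotone, and $\vartheta(U+U')\leq\vartheta(U)+\vartheta(U')$.

Choose local coordinates adapted to $U$. Order monomials by increasing total degree, then by decreasing degree along $U$, and then by any monomial order. Initial exponents define a valuation $\nu$, and $\deg_Us$ is a non-negative linear function of $\nu(s)$. The points of $\nu(R_m\setminus0)/m$ equidistribute in the Newton-Okounkov body \cite{KK}. The mean of a non-negative linear function on a convex body in $\R^d$ is at least $1/(d+1)$ times its maximum. So, for bases of $R_m$ adapted to $\nu$,
\begin{equation}\label{eq-mean}
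\lim_{m\to\infty}\ \mathrm{mean}\,(\deg_Us)/m\ \geq\ \vartheta(U)/(d+1).
\end{equation}

Let $y$ be a very general point of $B$. It is generic in $V$. Take $U=T_yB$ and a basis adapted both to $\nu$ and to $\ord_x$. By (\ref{eq-EKL}),
\[
\deg_Us\ \leq\ \ord_ys-\ord_Bs\ \leq\ \ord_ys-\ord_xs+tm .
\]
The means of $\ord_x$ and $\ord_y$ agree, since $x$ and $y$ are conjugate. Therefore
\begin{equation}\label{eq-tangent}
\vartheta(T_yB)\leq(d+1)t .
\end{equation}

Let $\vartheta_r$ be the infimum of $\vartheta(U)$ over subspaces of dimension $r$. Then $\vartheta_r\leq(d+1)e_r$, by (\ref{eq-tangent}). Given subspaces $U_r$ of dimension $r$, for $1\leq r\leq d$, choose a basis of $T_yV$ whose $r$-th vector lies in $U_r$. Leading forms have degree at most $\vartheta(U_r)m$ in the $r$-th coordinate. Hence $\vol(A)\leq d!\prod\vartheta_r$. Comparison with (\ref{eq-AI}) yields
\begin{equation}\label{eq-theta}
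\vartheta_r\geq c\,e_r\qquad\mbox{for all }r.
\end{equation}

{\em Step 3: the case without a gap.}
Let $M$ be a large constant depending only on $d$. Suppose that $e_{r+1}\leq Me_r$ for all $r$. Then $w^d\leq C\vol(A)$, by (\ref{eq-AI}).

The leading forms at $x$ of elements of $R_m$ span a space closed under partial derivatives. To see this, take a section with coefficients in $k_0(x)$ and differentiate the coefficients. So the set $\nu(R_m\setminus0)$ is stable under decreasing a coordinate. It lies in $[0,wm]^d$ and has at least $c(wm)^d$ elements. One of its elements thus has all coordinates at least $c'wm$. Every monomial of degree at most $c'wm$ is then an initial monomial, which proves (a).

{\em Step 4: the case with a gap.}
Let $r$ be maximal with $e_{r+1}>Me_r$. Then $e_{r+1}\geq M^{-d}w$. Take $t=2e_r$ and a component $B$ of dimension $r$. By (\ref{eq-tangent}), the subspace $U=T_yB$ has $\vartheta(U)\leq2(d+1)e_r$. It is the only subspace of dimension $r$ with this property, because the sum of two of them would violate (\ref{eq-theta}) for $r+1$. It is therefore defined over $k_0(y)$, and is the generic fibre of a saturated subsheaf $\cF\subset T_V$.

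The variety $B$ is an integral variety of $\cF$ of dimension $r$ through a generic point. So $\cF$ is a foliation with algebraic leaves. Uniqueness gives (i), and (\ref{eq-EKL}) gives (ii).

For (iii), put $\kappa:=K_\cF\cdot\gamma\geq0$. The conormal sheaf $\cN\subset\Omega_V$ of $\cF$ has degree $-\kappa$. Let $\cN/\cN'$ be its Harder-Narasimhan quotient of least slope. By semistability of $\Omega_V$,
\[
\mu_{\max}(\cN')\leq0,\qquad\mu_{\max}(\cN/\cN')\leq-\kappa/d,\qquad\mu_{\max}(\Omega_V/\cN)\leq\kappa .
\]
Let $\cG\supsetneq\cF$ be the annihilator of $\cN'$. Filter the trivial bundle $R_m\otimes\cO_V$ by the order of vanishing $j$ at the moving point. Refine by the degree $g$ of the leading form along $\cG$, and then by the degree $i$ along $\cF$ of its top part. Outside a subset of codimension two, the graded pieces embed in
\[
\cO(mA)\otimes S^{j-g}\cN'\otimes S^{g-i}(\cN/\cN')\otimes S^i(\Omega_V/\cN).
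\]
Their degrees add up to zero. Hence
\[
m\,(A\cdot\gamma)\ \geq\ \kappa\cdot\mathrm{mean}\left(\frac{g-i}{d}-i\right).
\]
Here $i\leq2(d+1)e_rm$. The mean of $g$ is at least $c\,e_{r+1}m$ for large $m$, by (\ref{eq-mean}) and (\ref{eq-theta}), with $c$ independent of $M$. For large $M$ we obtain (iii).
\end{proof}

\begin{lem}\label{lem-test}
Let $x$ be generic and let $\sigma>w(A)$. There is a smooth projective variety, mapping birationally onto the blow-up of $V$ at $x$, with very ample divisors whose general complete intersection curve $\Gamma$ satisfies
\[
0<A\cdot\Gamma<\sigma\,E\cdot\Gamma .
\]
Here $E$ is the pull-back of the exceptional divisor.
\end{lem}

\begin{proof}
The class $A-\sigma E$ is not pseudo-effective, since otherwise $A-\sigma'E$ would be big for all $0<\sigma'<\sigma$. Apply the duality theorem of \cite{BDPP}.
\end{proof}

\section{A deep class bounds the slopes of the cotangent bundle}\label{sec-slopes}

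We begin the proof of Proposition \ref{prop-c2}. By continuity and scaling it suffices to treat a nef $\Q$-divisor $\alpha$ on a minimal model $X'$, with
\[
1\leq\alpha^n\leq2\qquad\mbox{and}\qquad\lambda(\alpha)>T .
\]
For (\ref{eq-c2}) we may also assume that $\alpha$ is ample. Every non-zero $\xi\in\Lambda$ has $\|\xi\|_\alpha>T/2$. From now on constants depend only on $n$, and $T$ is large. Put $\deg\xi:=\xi\cdot\alpha^{n-1}$, computed on $X'$.

A {\em tensor bundle} on $X$, or on $X\times X$, is a direct summand of a sum of tensor products of the tangent and cotangent bundles of the factors. We use two standard facts.
\begin{enumerate}
\item[(F1)] If a tensor bundle twisted by a line bundle $E$ has a non-zero section, then $E$ is pseudo-effective \cite{CP}. In particular, $\Omega_X$ is semistable for every movable class.
\item[(F2)] Sections of tensor bundles are parallel for a Ricci-flat metric, and the holonomy of $X$ is $SU(n)$ \cite{Be}. So their values are invariant under $SL(T_xX)$, for each factor. In particular, $H^0(X,S^b\Omega_X)=0$ for $b>0$.
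\end{enumerate}

\begin{lem}\label{lem-balanced}
The divisor $\alpha$ is balanced on $X$.
\end{lem}

\begin{proof}
Otherwise Proposition \ref{prop-dichotomy} gives a foliation $\cF$. By (F1), property (iii) applies to every movable class. As $w(\alpha)\geq1$, we get $0\leq K_\cF\leq C\alpha$. Hence $K_\cF=0$ for large $T$. Then $\det\cF$ gives a holomorphic form of degree $n-\mathrm{rank}\,\cF$ on $X$, which is impossible.
\end{proof}

By the {\em slopes} of a bundle on a curve we mean its Harder-Narasimhan slopes.

\begin{lem}\label{lem-slopes}
There is an integer $C_1$, depending only on $n$, with the following property. Every minimal model $X''$ has a closed subset $\Sigma$ of codimension at least two such that, if a smooth projective curve $\Gamma$ maps to the smooth locus of $X''$ and not into $\Sigma$, then all slopes of $\Omega_{X''}|_\Gamma$ have absolute value at most $C_1\,\alpha\cdot\Gamma$.
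\end{lem}

\begin{proof}
By Lemma \ref{lem-balanced} we can choose large $m$ and $k\geq cm$, such that the sections of $L=m\alpha$ generically generate the jet bundle $J^kL$. Let $r_j$ be the rank of $J^jL$. Put $r:=r_k$ and $\epsilon:=2^{-n-3}/(n+1)$. Pick $r$ sections which generically form a basis of $J^kL$. Their Wronskian is a non-zero section of $rL$, because the canonical class is trivial.

Suppose that these sections span a subspace of dimension less than $(1-\epsilon)r$ in the fibre of $J^kL$ at a general point of a prime divisor $D$. Take a basis of their span adapted to the order of vanishing at that point. For $j\leq k$, at most $\min(r_j,(1-\epsilon)r)$ basis elements have order $\leq j$. Expanding the determinant, we see that the Wronskian vanishes there to order at least
\[
\sum_{j\leq k}\max\bigl(0,\,r_j-(1-\epsilon)r\bigr)\ \geq\ \frac{\epsilon k}{2n}\cdot\frac{\epsilon r}{2}.
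\]
Indeed, $r_j\geq(1-\epsilon/2)r$ for $j\geq(1-\epsilon/(2n))k$. It follows that $D\leq C\alpha$, which is impossible for large $T$. So the sections have corank at most $\epsilon r$ in $J^kL$ outside a closed subset $\Sigma$ of codimension at least two.

Let $\Gamma$ be as in the statement. Note that $L\cdot\Gamma\geq0$. We may assume that $\Omega|_\Gamma$ is unstable. Let
\[
0\to\cK\to\Omega|_\Gamma\to\cQ\to0
\]
be the sequence defining its semistable quotient of least slope $-\mu<0$. Then $\deg\cK=-\deg\cQ\geq\mu$, and all slopes lie in $[-\mu,n\mu]$.

Filter the algebra of jets multiplicatively. The maximal ideal has weight at least $1$, and its elements with differential in $\cK$ have weight at least $2$. Let $\cE$ be the quotient of $J^kL|_\Gamma$ by the jets of weight greater than $k$. It has a filtration with graded pieces $L\otimes S^a\cQ\otimes S^b\cK$, where $a+2b\leq k$. As $k\to\infty$, the mean exponent of a variable of weight $1$ is asymptotic to $k/(n+1)$, and that of a variable of weight $2$ to $k/(2n+2)$. For large $k$ we therefore have
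\[
\mathrm{rank}\,\cE\geq2^{-n}r,\qquad\mu(\cE)\leq L\cdot\Gamma-\frac{k\mu}{4(n+1)} .
\]

On the other hand, the saturation of the subsheaf of $\cE$ generated by our sections has non-negative degree. The quotient by it has rank at most $\epsilon r$, and its slope is at least $\mu_{\min}(J^kL|_\Gamma)\geq-k\mu$. So $\mu(\cE)\geq-2^n\epsilon k\mu$. The two estimates give $k\mu\leq8(n+1)\,m\,\alpha\cdot\Gamma$.
\end{proof}

\begin{cor}\label{cor-regular}
\begin{enumerate}
\item The morphism from $X'$ defined by $\alpha$ contracts no divisor.
\item Every non-zero pseudo-effective class in $\Lambda$ has degree at least $1$.
\item Let $\alpha$ be ample, and let $S\subset X'$ be a general complete intersection surface of divisors in a very ample multiple of $\alpha$. Then $T_{X'}|_S$ twisted by $C_1\alpha$ is nef, and $c_2(X')\cdot\alpha^{n-2}\leq C$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $D$ be a prime divisor. Run the minimal model program for the big divisor $D+C_1\alpha$. Suppose that, after some flops, a divisor is contracted on a minimal model $X''$. That divisor is $D$, since $\alpha$ is movable. The singular locus of $X''$ has codimension at least two in $D$. So a general complete intersection curve $\Gamma$, in a general fibre of the contraction of $D$, avoids the singular locus and is not contained in $\Sigma$. The conormal map $\cO(-D)|_\Gamma\to\Omega|_\Gamma$ is non-zero. Lemma \ref{lem-slopes}, applied to the normalization of $\Gamma$, gives $(D+C_1\alpha)\cdot\Gamma\geq0$, a contradiction.

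Thus a multiple of $D+C_1\alpha$ has no fixed component, which implies (1). By (\ref{eq-siu}) we get $D\leq n(\deg D+2C_1)\alpha$. For large $T$ this forces $\deg D\geq2C_1$, so that $D\leq2n(\deg D)\alpha$. The last inequality is linear in $D$, and so it holds for all pseudo-effective classes. This proves (2).

The surface $S$ lies in the smooth locus and meets $\Sigma$ in a finite set. Lemma \ref{lem-slopes} therefore gives the nefness in (3). The bound on $c_2$ follows from the inequality $c_2\leq c_1^2$ for nef $\Q$-twisted bundles on a surface.
\end{proof}

Only the lower bound in (\ref{eq-c2}) remains to be proved.

\section{The second Chern class is not small on a deep class}\label{sec-gap}

Keep the notation of Section \ref{sec-slopes}, with $\alpha$ ample on $X'$. Fix a large $N$ such that $H=N\alpha$ is very ample, and cut $X'$ by very general members of $|H|$ down to a surface $S$ and a curve $\Gamma_0$. The curve lies in the open set common to $X$ and $X'$. The bundle $\Omega|_{\Gamma_0}$ is semistable of degree $0$, by (F1) and the Mehta-Ramanathan theorem.

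\begin{lem}\label{lem-sections}
Put $\theta:=(4n)^{-n}$. For every integer $R\geq1$ there is $\varepsilon=\varepsilon(n,R)>0$, such that the inequality $c_2(X')\cdot\alpha^{n-2}<\varepsilon$ implies the following.
\begin{enumerate}
\item For all large divisible $m$ and all $0\leq k\leq Rm$, the ratio of $h^0(X,S^k\Omega_X(m\alpha))$ to $\mathrm{rank}(S^k\Omega_X)\,m^n\alpha^n/n!$ lies in $[1-\theta,1+\theta]$.
\item There is a dense open subset of $X$ such that, for every smooth projective curve $\Gamma\to X$ meeting it, all slopes of $\Omega_X|_\Gamma$ have absolute value at most $2n(\alpha\cdot\Gamma)/R$.
\end{enumerate}
\end{lem}

\begin{proof}
We compute on $X'$, with reflexive symmetric powers. The error terms below may depend on $X'$, $\alpha$ and $R$, but not on $k$.

A subsheaf of rank $u$ of a semistable bundle of slope $e$ on a curve has at most $u\max(0,e+1)$ sections. By successive restriction, a subsheaf of rank $u$ of $S^k\Omega(m\alpha)$ thus has at most
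\begin{equation}\label{eq-upper}
u\left(m^n\alpha^n/n!+O(m^{n-1})\right)
\end{equation}
sections. This gives the upper bound in (1).

For the lower bound put $\psi:=h^0-h^1$. Let $\cE$ be a reflexive sheaf on a normal projective variety of dimension at least $3$, and let $H$ be a general hyperplane section. The restriction sequence gives $\psi(\cE)-\psi(\cE(-H))\geq\psi(\cE|_H)$. The sheaf $\cE|_H$ is reflexive. Moreover $\psi$ vanishes on very negative twists of $\cE$ and of $\cE|_H$, by the Enriques-Severi lemma. Iterating, we obtain
\begin{equation}\label{eq-morse}
h^0(S^k\Omega(m\alpha))\ \geq\ \sum_{j\geq0}\binom{j+n-3}{n-3}\,\psi\bigl(S^k\Omega(\ell_j\alpha)|_S\bigr),\qquad\ell_j:=m-jN .
\end{equation}

Suppose that $\ell<-C_1(k+n)$. Then $H^1(S,S^k\Omega(\ell\alpha)|_S)=0$. This follows from Serre duality and Kodaira vanishing on the projectivization of $T_{X'}|_S$, by Corollary \ref{cor-regular}(3). The corresponding terms of (\ref{eq-morse}) are non-negative.

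For the other terms use $\psi=\chi-h^2$. By Riemann-Roch,
\[
\frac{\chi\bigl(S^k\Omega(\ell\alpha)|_S\bigr)}{\mathrm{rank}\,S^k\Omega}=N^{n-2}\left(\frac{\ell^2\alpha^n}{2}-\frac{k(k+n)}{n(n+1)}\,c_2(X')\cdot\alpha^{n-2}\right)+O(m).
\]
By Serre duality and restriction to $\Gamma_0$, the ratio of $h^2$ to the rank is at most $N^{n-2}\min(\ell,0)^2\alpha^n/2+O(m)$. Summing over $j$ gives
\[
\frac{h^0(S^k\Omega(m\alpha))}{\mathrm{rank}\,S^k\Omega}\ \geq\ \frac{m^n\alpha^n}{n!}-C\,\varepsilon\,R^nm^n+O(m^{n-1}).
\]
This proves (1) for small $\varepsilon$.

Take $k=Rm$. By (1) and (\ref{eq-upper}), on a dense open set the global sections generate a subbundle of $S^k\Omega_X(m\alpha)$ of at least $1-2\theta$ times the full rank. Let $\Gamma$ meet this set, and suppose that $\Omega_X|_\Gamma$ is unstable. Define $\cK$, $\cQ$ and $\mu$ as in the proof of Lemma \ref{lem-slopes}. Consider the quotient of $S^k\Omega_X|_\Gamma$ by the terms of degree greater than $k/(4n)$ in $\cK$. Its slopes are at most $-k\mu/2$. Its rank is at least $(4n)^{1-n}>2\theta$ times the full rank. So its twist by $m\alpha$ has a non-zero section. Hence $k\mu/2\leq m\,\alpha\cdot\Gamma$, which proves (2).
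\end{proof}

Let $\pi:P\to X$ be the bundle of lines in $T_X$, and let $Z\to X\times X$ be the bundle of lines in $T_{X\times X}$. Their dimensions are $d:=2n-1$ and $2d+1$. Let $\xi$ and $\xi_Z$ be the classes of $\cO(1)$. Then $\pi_*\cO(k\xi)=S^k\Omega_X$ and $K_P=-n\xi$. Subscripts $1$ and $2$ denote pull-backs from the two factors of a product. The group $\Gm$ acts on $Z$ by scaling one summand of $T_{X\times X}$. Outside a subset of codimension $n$, the variety $Z$ is the $\Gm$-bundle over $P\times P$ with class $\xi_1-\xi_2$.

Let $\cA$ be a subsheaf of the tangent or cotangent bundle of $P$, $Z$ or $P\times P$. Write $c_1(\cA)$ as a combination of tautological classes minus a class $h(\cA)$ from $X$ or $X\times X$. These tangent and cotangent bundles are extensions of subbundles of tensor bundles twisted by tautological classes. For the relative tangent bundle, use that it is a twist of an exterior power of its dual. By (F1), $h(\cA)$ is pseudo-effective.

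If $h(\cA)=0$, then $\cA$ agrees with its saturation in codimension one. Indeed, by (F1) their determinants differ by an effective divisor with tautological class, and such a divisor is zero by (F2).

\begin{lem}\label{lem-subsheaves}
Let $\cH\subset T_P$ be the inverse image of $\cO(-\xi)\subset\pi^*T_X$.
\begin{enumerate}
\item A non-zero subsheaf $\cA\subset T_P$ with $h(\cA)=0$ agrees in codimension one with $T_{P/X}$, $\cH$ or $T_P$.
\item A non-zero subsheaf $\cA\subset T_{P\times P}$ with $h(\cA)=0$ contains, in codimension one, the bundle $T_{P/X}$ of one of the factors.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The invariant $h$ is additive. So it vanishes on $\cA\cap T_{P/X}$ and on the image of $\cA$ in $\pi^*T_X$. The Pl\"ucker vectors of these two sheaves are sections of tensor bundles. By (F2), both sheaves agree in codimension one with subbundles which are $SL_n$-homogeneous on each fibre. The first is thus $0$ or $T_{P/X}$, and the second is $0$, $\cO(-\xi)$ or $\pi^*T_X$.

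It remains to exclude the case $\cA\cap T_{P/X}=0$. In that case $\cO(-\xi)$ lifts to $T_P$ in codimension one, and hence everywhere. Use local coordinates $(z,u)$ on the total space of $T_X$. The lift is represented by a vector field
\[
\sum u^i\partial_{z^i}+\sum q^i(z,u)\,\partial_{u^i},
\]
with $q^i$ quadratic in $u$. The representative is unique up to a linear form times the Euler field. Exactly one representative is divergence free for the volume form induced by that of $X$. These representatives glue, and their coefficients define a holomorphic connection on $T_X$. Then $c_2(X)=0$ in real cohomology, and $X$ is covered by a torus, by Yau's theorem. This is a contradiction.

(2) If $\cA$ meets one of the two summands of $T_{P\times P}$, apply (1) to the intersection on general slices. Otherwise $\cA$ projects injectively to both summands. By (1), $c_1(\cA)$ is then a positive multiple of $\xi_1$ and also of $\xi_2$, which is impossible.
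\end{proof}

We now choose parameters, all depending only on $n$. First choose a small $v_0>0$, and then a large integer $t$. Choose a rational $\delta>0$ with $v_0/2\leq\delta^nt^{n-1}\leq v_0$, and an integer $R\geq4nt/\delta$. Note that $\delta\to0$ as $t\to\infty$. {\em Assume for contradiction that $c_2(X')\cdot\alpha^{n-2}<\varepsilon(n,R)$.} Set
\[
A:=\delta\alpha+t\xi\ \mbox{ on }P,\qquad A_Z:=\delta(\alpha_1+\alpha_2)+t\xi_Z\ \mbox{ on }Z .
\]
The decomposition into $\Gm$-weights is
\begin{equation}\label{eq-weights}
H^0(Z,mA_Z)=\bigoplus_{i+j=tm}H^0(P,m\delta\alpha+i\xi)\otimes H^0(P,m\delta\alpha+j\xi).
\end{equation}
By Lemma \ref{lem-sections}(1), the divisor $\delta\alpha+k\xi$ is big for rational $0<k\leq2t$, and
\begin{equation}\label{eq-volumes}
cv_0\leq\vol(A)\leq Cv_0,\qquad\vol(A_Z)\geq c\,t\,v_0^2 .
\end{equation}
By Lemma \ref{lem-sections}(2), every slope $\mu$ of $\Omega_X$ on a curve $\Gamma$ through a general point satisfies
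\begin{equation}\label{eq-small}
t\,|\mu|\leq\tfrac12\,\delta\,\alpha\cdot\Gamma .
\end{equation}

\begin{lem}\label{lem-both}
For suitable $v_0$ and $t$ we have $w(A)<1/12$, and some multiple $m_0A_Z$ separates jets of order $(2d+1)m_0$ at generic points.
\end{lem}

\begin{proof}
The class $\xi$ is nef on $\pi^{-1}(\Gamma_0)$, with top self-intersection zero. As $\Gamma_0$ moves in a covering family, $\gamma:=N^{1-n}\xi^{n-1}\cdot\pi^{-1}(\Gamma_0)$ is a movable class. It vanishes on $\xi$ and restricts to $\deg$ on $\Lambda$. Hence $\Omega_P$ is $\gamma$-semistable of degree $0$. On $Z$ we use the sum of the analogous classes over $\Gamma_0\times\{x\}$ and $\{x\}\times\Gamma_0$.

Suppose that $A$ or $A_Z$ is not balanced, and let $\cF$ be the foliation of Proposition \ref{prop-dichotomy}. The widths are bounded below in terms of $v_0$, by (\ref{eq-volumes}), while the $\gamma$-degrees of $A$ and $A_Z$ are at most $4\delta$. So property (iii) gives $h(\cF)\cdot\gamma<1$ for large $t$. Then $h(\cF)=0$, by Corollary \ref{cor-regular}(2).

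Consider $P$ first. The distribution $\cH$ is not integrable, so $\cF=T_{P/X}$, by Lemma \ref{lem-subsheaves}. By (ii), some section of $S^{tm}\Omega_X(m\delta\alpha)$ vanishes to order at least $w(A)m/2$ at a generic point of $X$. Restrict it to a general curve given by Lemma \ref{lem-test} for $\alpha$ and $\sigma=2w(\alpha)$. Using (\ref{eq-small}) and Lemma \ref{lem-balanced}, we get $w(A)\leq8\delta\,w(\alpha)\leq C\delta$. For large $t$ this contradicts (\ref{eq-volumes}). So $A$ is balanced, and $w(A)\leq Cv_0^{1/d}<1/12$ for small $v_0$.

Consider $Z$ next. By (i), the foliation is $\Gm$-invariant. It descends to a subsheaf of the Atiyah bundle of $\cO(\xi_1-\xi_2)$ on $P\times P$. Suppose that $\cF$ is not tangent to the orbits. Then this subsheaf embeds in $T_{P\times P}$, with $h=0$. By Lemma \ref{lem-subsheaves}(2), it splits the Atiyah sequence of $\cO(1)$ on a general fibre ${\mathbb P}^{n-1}$ of one factor. This is impossible.

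So the leaves contain the orbits. By (ii), a non-zero element of one summand of (\ref{eq-weights}) vanishes to order at least $w(A_Z)m/2$ at a generic point of $P\times P$. For $0\leq i\leq tm$, the divisor $2mA-(m\delta\alpha+i\xi)$ is big. Hence sections of $m\delta\alpha+i\xi$ vanish to order at most $2m\,w(A)$ at a generic point of $P$. We get $w(A_Z)\leq8w(A)<1$, which contradicts (\ref{eq-volumes}) for large $t$.

Thus $A_Z$ is balanced. Its volume tends to infinity with $t$, and the assertion about jets follows.
\end{proof}

\begin{proof}[Completion of the proof of Proposition \ref{prop-c2}]
Fix a generic point $z\in Z$, lying over $(y,y')\in P\times P$. Put $\sigma:=1/12$. Apply Lemma \ref{lem-test} to $A$ and $y$, to obtain a covering family of curves $\Gamma$ with $0<A\cdot\Gamma<\sigma E\cdot\Gamma$.

Let $\mu$ be the largest absolute value of a slope of $\pi^*\Omega_X|_\Gamma$. The bundle $\cO(\xi)$ is a quotient of $\pi^*\Omega_X$, so $\xi\cdot\Gamma\geq-\mu$. Together with (\ref{eq-small}) this gives
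\begin{equation}\label{eq-degrees}
\delta\,\alpha\cdot\Gamma\leq2A\cdot\Gamma,\qquad t\,|\xi\cdot\Gamma|\leq A\cdot\Gamma,\qquad t\mu\leq A\cdot\Gamma .
\end{equation}
Since $\Omega_{P/X}\subset\pi^*\Omega_X(-\xi)$, the slopes of $\Omega_P|_\Gamma$ are at most $2\mu$. We may assume $t>2d$. Then $T_P|_\Gamma$ twisted by $A/d$ is ample.

Take $m_0$ as in Lemma \ref{lem-both}, with $m_0\delta\alpha$ integral. Choose a divisor $H'$ on $X$ such that $t\xi_Z+H'_1+H'_2$ is globally generated. Spread out all the data and reduce to an algebraically closed field of characteristic $p\equiv1\pmod{m_0}$, with $p$ large. Separation of jets at $z$ persists, and so does the above ampleness for general $\Gamma$. Set
\[
B:=(p-1)\delta\alpha+H',\qquad W:=F_*\cO_P(B),\qquad r:=\mathrm{rank}\,W=p^d,
\]
where $F$ is the Frobenius morphism of $P$.

The bundle $F^*W$ has a filtration with graded pieces $\cO(B)\otimes{\rm T}^i$, for $0\leq i\leq d(p-1)$. Here ${\rm T}^i$ is the truncated symmetric power of $\Omega_P$, a subbundle of $\Omega_P^{\otimes i}$ \cite[Section 3]{Sun}. In particular,
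\begin{equation}\label{eq-c1W}
c_1(W)\equiv\frac rp\left(B+\frac{p-1}{2}K_P\right).
\end{equation}

{\em Step 1: a generic isomorphism.}
The divisor
\[
pt\xi_Z+B_1+B_2=(p-1)A_Z+(t\xi_Z+H'_1+H'_2)
\]
separates jets of order $(p-1)\dim Z$ at $z$. Its sections therefore surject onto $\cO_Z/{\mathfrak m}_z^{[p]}$, where ${\mathfrak m}^{[p]}$ denotes the ideal generated by $p$-th powers. With a fibre coordinate $u$ on the $\Gm$-bundle such that $u(z)=1$, this ring is
\[
\bigl(\cO_{P\times P}/{\mathfrak m}_{(y,y')}^{[p]}\bigr)[u]/(u^p-1).
\]
The surjection respects $\Gm$-weights modulo $p$. Its part of weight zero is a surjection
\[
\bigoplus_{k=0}^tH^0(W(k\xi))\otimes H^0(W((t-k)\xi))\longrightarrow W_y\otimes W_{y'}
\]
onto the fibre of $W\boxtimes W$ at $(y,y')$. Choose $r^2$ homogeneous elements mapping to a basis. They define a homomorphism
\[
\Phi:\ \bigoplus_{a=1}^{r^2}\cO\bigl(-k_a\xi_1-(t-k_a)\xi_2\bigr)\longrightarrow W\boxtimes W
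\]
on $P\times P$, which is an isomorphism at $(y,y')$.

{\em Step 2: the rank on the diagonal.}
On the diagonal, every column of $\Phi$ is a global section of the same bundle $W\otimes W(t\xi)$. By the projection formula, the rank of $\Phi$ at $(y,y)$ is at most
\[
h^0(W\otimes W(t\xi))\ \leq\ \sum_ih^0\bigl({\rm T}^i(2B+pt\xi)\bigr).
\]
Let a non-zero section of ${\rm T}^i(2B+pt\xi)$ vanish to order $j$ at $y$, and restrict it to a general $\Gamma$. Tensor powers of a nef bundle on a curve are nef \cite{Ba}. So line subbundles of ${\rm T}^i|_\Gamma$ have degree at most $i(A\cdot\Gamma)/d\leq p\,A\cdot\Gamma$. By (\ref{eq-degrees}),
\[
j\,E\cdot\Gamma\ \leq\ p\,A\cdot\Gamma+(2B+pt\xi)\cdot\Gamma\ \leq\ 4p\,A\cdot\Gamma+O(1),
\]
where $O(1)$ is independent of $p$. Thus $j\leq5\sigma p$ for large $p$. The ranks of the ${\rm T}^i$ add up to $r$. Counting jets at $y$, we find that the rank of $\Phi$ at $(y,y)$ is at most $r(6\sigma p)^d\leq r^2/2$.

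{\em Step 3: the determinant.}
The restriction of $\det\Phi$ to $\{y\}\times P$ is non-zero, by Step 1. It vanishes to order at least $r^2/2$ at $y$, by Step 2. By (\ref{eq-c1W}), its divisor has class $r^2(B/p+k'\xi)$, for some $k'$ with $|k'|\leq t$. Intersecting with a general $\Gamma$ and using (\ref{eq-degrees}), we obtain
\[
\tfrac12\,E\cdot\Gamma\ \leq\ 3A\cdot\Gamma+O(1/p)\ \leq\ \tfrac14\,E\cdot\Gamma+O(1/p).
\]
This is false for large $p$. Hence $c_2(X')\cdot\alpha^{n-2}\geq\varepsilon(n,R)$, and $R$ depends only on $n$.
\end{proof}

\end{document}
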